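\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}[Theorem]{Problem}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frk}{\mathfrak k}
\newcommand{\frn}{\mathfrak n}
\newcommand{\frt}{\mathfrak t}
\newcommand{\caO}{\mathcal O}
\newcommand{\caV}{\mathcal V}
\newcommand{\caL}{\mathcal L}
\newcommand{\ch}{c^{\hbar}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}
\pagestyle{plain}
\title{Stabilizer varieties and positivity for orbits in the flag variety}
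\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The polynomials of [Wyser-Yong '17] for symmetric orbit closures are the leading terms of equivariant Chern-Schwartz-MacPherson classes. For a large family of actions with finitely many orbits, we show that the entire Chern-Schwartz-MacPherson class of an orbit is the class of one irreducible variety. For Schubert cells this proves the equivariant positivity conjecture of [Aluffi-Mihalcea '16], in a stronger form and for all Kac-Moody groups. For symmetric orbits it gives a nonnegative deformation of the Wyser-Yong polynomials, and log-concavity. We also show that two sign rules suggested for equivariant $K$-theory are false.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
B.~Wyser and A.~Yong \cite{WY} attached polynomials $\Upsilon_\pi$ with nonnegative coefficients to the orbit closures of $O_n$ and $Sp_{2n}$ in the flag variety. In small cases they saw that the $K$-theoretic refinements for $O_n$ alternate in sign. Since these closures need not have rational singularities, M.~Brion's theorem \cite{Brion02} does not account for this.

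Which refinements of the class of an orbit closure stay positive, however singular the closure is? We answer this for the equivariant {\bf Chern-Schwartz-MacPherson (CSM) class} of the orbit, whose leading term is the class of the closure.

The question has been studied most for the orbits of a Borel subgroup, that is, for Schubert cells. P.~Aluffi and L.~Mihalcea conjectured that their CSM classes are nonnegative combinations of Schubert classes, first for Grassmannians \cite{AM09} and then for all $G/P$ \cite{AM16}. J.~Huh \cite{Huh} proved the Grassmannian case. Aluffi, Mihalcea, J.~Sch\"urmann and C.~Su \cite{AMSS23} proved the general case, using characteristic cycles of Verma modules. Both results are about non-equivariant classes. The paper \cite{AM16} also makes a stronger conjecture:
\begin{quote}
\emph{The Schubert coefficients of the $T$-equivariant CSM class of a Schubert cell are polynomials in the simple roots with nonnegative coefficients.}
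\end{quote}
This is positivity in the sense of W.~Graham \cite{Graham}. It was left open in \cite{AMSS23}, and we know of no earlier proof.

We prove this conjecture. Each coefficient turns out to be the multidegree of an explicit irreducible subvariety of the Borel subalgebra (Theorem~\ref{thm:schubert}). Positivity also holds for Kac-Moody groups (Theorem~\ref{thm:km}), to which the argument of \cite{AMSS23} does not apply. Both statements come from one theorem about group actions (Theorem~\ref{thm:main}), which covers the orbits of every symmetric subgroup as well.

\subsection{CSM classes and stabilizer varieties}\label{sec:setup}
We work over $\C$, in equivariant Chow groups \cite{EG}. Let $H$ be a connected linear algebraic group with Lie algebra $\frh$. Let $X$ be a quasiprojective variety, possibly singular, with a linearized $H$-action.

Given an orbit $Q\subseteq X$, choose an equivariant resolution $f:Z\to\overline Q$ that is an isomorphism over $Q$, and for which $D=Z\setminus f^{-1}(Q)$ is a simple normal crossing divisor. The equivariant CSM class of $Q$ \cite{Ohmoto} is given by the formula of \cite{Aluffi99}:
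\begin{equation}\label{eqn:log}
f_*\bigl(c^H(T_Z(-\log D))\cap[Z]\bigr)=\sum_{i=0}^{\dim Q}c_i(Q),\qquad c_i(Q)\in A^H_i(X).
\end{equation}
It does not depend on $f$, and $c_{\dim Q}(Q)=[\overline Q]$. Let $\C^*$ act trivially on $X$, and let $\hbar$ be its standard character. We use the homogeneous form
\[\ch(Q)=\sum_i \hbar^i\,c_i(Q)\in A_0^{H\times\C^*}(X).\]

Let $\frh_x$ be the Lie algebra of the stabilizer $H_x$. The set
\[\Lambda^\circ_Q=\{(x,\xi)\in Q\times\frh \mid \xi\in\frh_x\}\]
is a vector bundle over $Q$, of total dimension $\dim\frh$. Its closure $\Lambda_Q\subseteq X\times\frh$ is the {\bf stabilizer variety} of $Q$. Here $H$ acts on $\frh$ by the adjoint action and $\C^*$ acts by scaling. Pullback identifies the equivariant Chow groups of $X$ and of $X\times\frh$, so we regard $[\Lambda_Q]$ as an element of $A_0^{H\times\C^*}(X)$.

Call an orbit $Q$ {\bf isolated} if there are a point $x\in Q$ and a torus $S\subseteq H_x$ such that all $S$-fixed points of $X$ in some neighborhood of $x$ lie in $Q$. Schubert cells and orbits of symmetric subgroups are isolated (Lemma~\ref{lem:isolated}).

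\begin{Theorem}\label{thm:main}
Suppose that $X$ has finitely many $H$-orbits and that all of them are isolated. Then for every orbit $Q$,
\[\ch(Q)=[\Lambda_Q].\]
\end{Theorem}

\subsection{Schubert cells}
Let $G$ be a connected reductive group, and let $T\subseteq B\subseteq P$ be a maximal torus, a Borel subgroup and a parabolic subgroup. The roots of $B$ are positive, and a character is identified with the first Chern class of the corresponding representation. For a minimal coset representative $w$, put
\[X_w^\circ=BwP/P,\qquad X_w=\overline{X_w^\circ},\qquad X^w=\overline{B^-wP/P}.\]
Define polynomials $c(w;u)$ in $\hbar$ and the characters of $T$ by
\begin{equation}\label{eqn:expansion}
\ch(X_w^\circ)=\sum_{u\le w}c(w;u)\,[X_u].
\end{equation}

Let $\frb^{\reg}\subseteq\frb$ consist of the elements whose projection to $\frt$ is killed by no root. Each $\xi\in\frb^{\reg}$ is $B$-conjugate to a regular element of $\frt$. So the vector field of $\xi$ has exactly one zero $\phi_w(\xi)$ in each cell $X_w^\circ$. For $u\le w$ set
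\[\caV_{u,w}=\overline{\{\xi\in\frb^{\reg}\mid\phi_w(\xi)\in X^u\}}\subseteq\frb.\]
The weights of $T\times\C^*$ on $\frb$ are $\hbar$, and $\hbar+\alpha$ for the positive roots $\alpha$.

\begin{Theorem}\label{thm:schubert}
For $u\le w$, the variety $\caV_{u,w}$ is irreducible of codimension $\ell(u)$, and $c(w;u)$ is its $(T\times\C^*)$-equivariant class. Hence $c(w;u)$ is a sum of $\deg\caV_{u,w}\geq 1$ products, each having $\ell(u)$ factors of the form $\hbar$ or $\hbar+\alpha$ with $\alpha>0$.
\end{Theorem}

Setting $\hbar=1$ proves the conjecture of \cite{AM16}. Setting the roots to $0$ as well shows that the non-equivariant coefficient is $\deg\caV_{u,w}$.

\begin{Example}
Let $G/P=GL_3/B$ and $w=321$. Write
\[\xi=\begin{pmatrix}t_1&a&c\\0&t_2&b\\0&0&t_3\end{pmatrix}.\]
The flag $\phi_w(\xi)$ is spanned by the eigenvectors for $t_3,t_2,t_1$, in that order. It lies in $X^{213}$ when the first coordinate of the $t_3$-eigenvector vanishes. That condition is $ab+c(t_3-t_2)=0$, an equation of weight $2\hbar+\alpha_1+\alpha_2$. Table~\ref{tab:gl3} lists all six varieties.\qed
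\end{Example}

\begin{table}[h]
\begin{tabular}{|c|l|l|}
\hline
$u$ & Equations of $\caV_{u,321}$ & $c(321;u)$\\ \hline
$123$ & none & $1$\\ \hline
$213$ & $ab+c(t_3-t_2)=0$ & $2\hbar+\alpha_1+\alpha_2$\\ \hline
$132$ & $ab+c(t_1-t_2)=0$ & $2\hbar+\alpha_1+\alpha_2$\\ \hline
$231$ & $a=c=0$ & $(\hbar+\alpha_1)(\hbar+\alpha_1+\alpha_2)$\\ \hline
$312$ & $b=c=0$ & $(\hbar+\alpha_2)(\hbar+\alpha_1+\alpha_2)$\\ \hline
$321$ & $a=b=c=0$ & $(\hbar+\alpha_1)(\hbar+\alpha_2)(\hbar+\alpha_1+\alpha_2)$\\ \hline
\end{tabular}
\medskip
\caption{The CSM class of the big cell of $GL_3/B$}\label{tab:gl3}
\end{table}

Schubert varieties of a Kac-Moody group are finite-dimensional and projective \cite[Chapter~7]{Kumar}. So \eqref{eqn:expansion} makes sense for them, in $A_*^{T\times\C^*}(X_w)$.

\begin{Theorem}\label{thm:km}
Let $G$ be any Kac-Moody group and $P$ a standard parabolic subgroup. For $u\le w$, the coefficient $c(w;u)$ is a nonempty sum of products of $\ell(u)$ factors of the form $\hbar$ or $\hbar+\alpha$ with $\alpha>0$.
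\end{Theorem}

By linearity, the CSM class of any nonnegative $B$-invariant constructible function is positive in the same sense. This covers Schubert varieties themselves. It also covers their equivariant Chern-Mather classes whenever the local Euler obstruction is nonnegative, as it is for Grassmannians \cite{BFL} and Lagrangian Grassmannians \cite{LR}.

\subsection{Symmetric orbits}
Let the invertible lower triangular matrices act on symmetric or skew-symmetric matrices by $A\mapsto bAb^t$. The entry $A_{ij}$ has weight $x_i+x_j$. The orbits $Q_\pi$ of invertible matrices correspond to the orbits of $O_n$ or $Sp_{2n}$ on the flag variety. They are indexed by involutions or by fixed point-free involutions $\pi$, and $[\overline{Q_\pi}]=\Upsilon_\pi$; see \cite{MP}. Define the polynomial
\[\Upsilon^\hbar_\pi=\ch(Q_\pi)=\hbar^{\dim Q_\pi}\Upsilon_\pi+(\text{lower powers of }\hbar).\]

\begin{Corollary}\label{cor:upsilon}
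$\Upsilon_\pi^\hbar$ is the multidegree of the irreducible variety
\[\overline{\{(A,\xi)\mid A\in Q_\pi,\ \xi\text{ lower triangular},\ \xi A+A\xi^t=0\}}.\]
In particular, it is a sum of products of the linear forms $x_i+x_j$, $\hbar$, and $\hbar+x_i-x_j$ with $i>j$.
\end{Corollary}

\begin{Example}
Take symmetric $2\times2$ matrices. For $\pi=\id$ the variety is $\{\xi=0\}$. For $\pi=(1,2)$ it is cut out by $A_{11}$, $\xi_{11}+\xi_{22}$ and $\xi_{21}A_{12}+\xi_{22}A_{22}$. Thus
\[\Upsilon^\hbar_{\id}=\hbar^2(\hbar+x_2-x_1),\qquad \Upsilon^\hbar_{(1,2)}=2x_1\hbar\,\bigl((\hbar+x_2-x_1)+(x_1+x_2)\bigr).\]
Their leading coefficients are $\Upsilon_{\id}=1$ and $\Upsilon_{(1,2)}=2x_1$.\qed
\end{Example}

The irreducibility of $\Lambda_Q$ also gives inequalities.

\begin{Corollary}\label{cor:logconcave}
Let $Q$ be a Schubert cell in $G/P$, or an orbit on $G/B$ of the identity component of a symmetric subgroup. For a nef line bundle $L$, the numbers $a_i=\int c_1(L)^i\cap c_i(Q)$ satisfy $a_i^2\ge a_{i-1}a_{i+1}$.
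\end{Corollary}

\subsection{Organization}
Section~2 states two negative results in $K$-theory, one of which concerns the sign pattern seen in \cite{WY}. Section~3 proves the results above, and Section~4 proves those of Section~2. Section~5 compares our method with earlier work and records what remains open.

\section{Signs in $K$-theory}
It is natural to expect that these positivity statements lift to $K$-theory. Two candidate lifts appear in the literature, and both fail.

The first is the alternation observed in \cite[Section~2.1]{WY}. Let $\Upsilon^K_\pi$ be the $K$-polynomial of $\overline{Q_\pi}$ in the space of symmetric matrices, where $A_{ij}$ has multidegree $x_ix_j$. Up to a change of variables this is the orthogonal Grothendieck polynomial of \cite{MP}. The expectation is that the terms of $\Upsilon^K_\pi(1-x_1,1-x_2,\ldots)$ of degree $d$ have sign $(-1)^{d-\deg\Upsilon_\pi}$.

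\begin{Proposition}\label{prop:wy}
Let $\pi=(1,3)(2,5)(4,6)$. Then $\deg\Upsilon_\pi=5$, but the monomial $x_1^5x_2^5x_3^3x_4^3$ of degree $16$ has coefficient $+1$ in $\Upsilon^K_\pi(1-x_1,1-x_2,\ldots)$. For $n\ge9$, the same holds for the matrix $O_n$-orbit closure used in \cite{WY}.
\end{Proposition}

The second concerns the {\bf motivic Chern class} $MC_y$, the $K$-theoretic analogue of the CSM class. In $K_T(G/B)[y]$, write
\[MC_y(X_w^\circ)=\sum_{u\le w}k(w;u)\,[\caO_{X_u}].\]
Aluffi, Mihalcea, Sch\"urmann and Su \cite{AMSS24} conjectured that
\begin{equation}\label{eqn:amss}
(-1)^{\ell(w)-\ell(u)}k(w;u)\in\Z_{\ge0}[y][e^{-\alpha_1},\ldots,e^{-\alpha_r}],
\end{equation}
where $\alpha_1,\ldots,\alpha_r$ are the simple roots. Let $R_{u,w}(q)$ be the Kazhdan-Lusztig $R$-polynomial.

\begin{Proposition}\label{prop:amss}
As all $e^{-\alpha_i}$ tend to $0$, the coefficient $k(w;u)$ tends to $R_{u,w}(-y)$. Consequently \eqref{eqn:amss} is false in type $D_4$.
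\end{Proposition}

\section{Proofs of the results of Section~1}

\subsection{Proof of Theorem~\ref{thm:main}}
Put $m=\dim\frh$, and let $f:Z\to\overline Q$ and $D$ be as in Section~\ref{sec:setup}. Since $H$ is connected, it preserves each component of $D$. So each $\xi\in\frh$ defines a section of $T_Z(-\log D)$, depending linearly on $\xi$. Together these form an $(H\times\C^*)$-invariant section $\sigma$ of the bundle
\[E=T_Z(-\log D)\otimes\C_\hbar\quad\text{on } Z\times\frh.\]
The rank of $E$ is $\dim Z$, and \eqref{eqn:log} says that
\[\ch(Q)=(f\times\id)_*\bigl(c_{\rm top}(E)\cap[Z\times\frh]\bigr).\]
The class $c_{\rm top}(E)\cap[Z\times\frh]$ is the image of the localized top Chern class of $\sigma$, an $m$-dimensional class on the zero scheme of $\sigma$ \cite[Section~14.1]{Fulton}. That construction is equivariant, by applying it on the mixing spaces of \cite{EG}. Hence $\ch(Q)$ comes from $A_m^{H\times\C^*}(W)$, where
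\[W=(f\times\id)\bigl(\sigma^{-1}(0)\bigr)\subseteq\overline Q\times\frh.\]
The set $W$ is closed because $f$ is proper.

If $\sigma(z,\xi)=0$, then $\xi\in\frh_z\subseteq\frh_{f(z)}$. So $W$ lies in the union of the finitely many irreducible $m$-dimensional sets $\Lambda^\circ_{Q'}$. It follows that $\dim W\le m$, and that every $m$-dimensional component of $W$ is a stabilizer variety. Therefore
\begin{equation}\label{eqn:sum}
\ch(Q)=\sum_{\Lambda_{Q'}\subseteq W}n_{Q'}[\Lambda_{Q'}],\qquad n_{Q'}\in\Z.
\end{equation}
Over $Q$, the map $f$ is an isomorphism and $\sigma$ is the surjection $\frh\to T_Q$. There the zero scheme of $\sigma$ is the smooth variety $\Lambda_Q^\circ$, of the expected dimension. So $n_Q=1$.

The next lemma shows that \eqref{eqn:sum} has no other term. To apply it to an orbit $Q'$, take $x\in Q'$ and $S\subseteq H_x$ as in the definition of an isolated orbit. Call $\xi\in{\rm Lie}(S)$ {\bf generic} if $d\chi(\xi)\ne0$ for every nontrivial character $\chi$ of $S$. Generic elements exist, and $(x,\xi)\in\Lambda_{Q'}$ for each of them.

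\begin{Lemma}\label{lem:key}
With this notation, if $\xi$ is generic and $(x,\xi)\in W$, then $Q'=Q$.
\end{Lemma}
\begin{proof}
Choose $z\in f^{-1}(x)$ with $\sigma(z,\xi)=0$. The stabilizer of $z$ in $S$ has $\xi$ in its Lie algebra. Since $\xi$ is generic, $z$ is fixed by $S$. The fixed locus $Z^S$ is smooth, with tangent space $(T_zZ)^S$ at $z$. Let $C$ be its component through $z$.

Let $D_j$ be a component of $D$ containing $z$, with local equation $y_j$. The torus $S$ acts on the normal line $T_zZ/T_zD_j$ by a character $\chi_j$. Pairing the section $\sigma(\cdot,\xi)$ with $dy_j/y_j$ gives the regular function $\xi(y_j)/y_j$, whose value at $z$ is $\pm d\chi_j(\xi)$. This value is zero, so $\chi_j$ is trivial. Thus $(T_zZ)^S$ surjects onto the normal line, and $C\not\subseteq D_j$.

As $C$ is irreducible, $C\setminus D$ is dense in $C$. Its image under $f$ consists of $S$-fixed points of $Q$, and has $x$ in its closure. But the $S$-fixed points near $x$ lie in $Q'$. Hence $Q'=Q$.
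\end{proof}

This proves Theorem~\ref{thm:main}.\qed

\subsection{Isolated orbits}
\begin{Lemma}\label{lem:isolated}
Each of the following actions has finitely many orbits, all isolated:
\begin{enumerate}
\item[(a)] $B$ on a Schubert variety, for $G$ reductive or Kac-Moody;
\item[(b)] the identity component $K$ of a symmetric subgroup $G^\theta$ on $G/B$;
\item[(c)] the lower triangular group on symmetric or skew-symmetric matrices.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) The orbits are the cells, each cell contains a $T$-fixed point, and there are finitely many such points. Take $S=T$.

In the other cases $X$ is smooth. It then suffices to find $x\in Q$ and a torus $S\subseteq H_x$ with $(T_xX)^S\subseteq T_xQ$. Indeed, $Q^S\subseteq X^S$ are then smooth varieties with the same tangent space at $x$, so they agree near $x$.

(b) There are finitely many orbits, and every Borel subgroup $B'$ contains a $\theta$-stable maximal torus $T'$ \cite{Springer}. Let $S$ be the identity component of $(T')^\theta$, and let $\frn'$ be the nilradical of $\frb'$. The conormal space to the $K$-orbit at $B'$ is
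\[(\frk+\frb')^\perp=\frg^{-\theta}\cap\frn'\subseteq\frn'\cap\theta(\frn').\]
Choose a cocharacter $\lambda$ of $T'$ that is positive on the roots of $\frn'$. Then $\lambda+\theta\lambda$ is a cocharacter of $S$ that is positive on the roots of $\frn'\cap\theta(\frn')$. So $S$ has no zero weight on the conormal space.

(c) Every orbit contains a matrix $A$ that is, up to signs, a partial permutation matrix \cite{Szechtman}. In the symmetric case we may take its nonzero entries to be $1$. Let $S$ be the identity component of the stabilizer of $A$ in the diagonal torus. For $i\ge j$, the weight $x_i+x_j$ is trivial on $S$ only if $A_{ij}\ne0$, or if $A_{ii}=A_{jj}=1$. The corresponding weight vector is a multiple of $\xi A+A\xi^t$, with $\xi=E_{ii}$ in the first case and $\xi=E_{ij}$ in the second. So it is tangent to the orbit.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:schubert}}\label{sec:proof-schubert}
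We use the following standard fact \cite[Chapter~8]{MS}. A torus-stable subvariety of a representation has a Gr\"obner degeneration to a union of coordinate subspaces with multiplicities. So if it has codimension $d$, its class is a sum of products of $d$ weights of the representation. If it is a cone, the number of products is its degree.

Write $\Lambda_w$ for the stabilizer variety of $X_w^\circ$, and let $p:G/P\times\frb\to\frb$ be the projection. The classes $[X^u]$ are dual to the classes $[X_u]$. So Theorem~\ref{thm:main} and Lemma~\ref{lem:isolated}(a) give
\begin{equation}\label{eqn:push}
c(w;u)=p_*\bigl([\Lambda_w]\cdot[X^u\times\frb]\bigr).
\end{equation}

Let $F_v$ be the fiber of $\Lambda_w$ over the $T$-fixed point $v\le w$. A subgroup of $B$ acts simply transitively on $X_v^\circ$, so the part of $\Lambda_w$ over $X_v^\circ$ is isomorphic to $X_v^\circ\times F_v$. Since $\Lambda_w$ is irreducible,
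\[\ell(v)+\dim F_v\le\dim\frb,\quad\text{with equality only for } v=w.\]
The intersection $X_v^\circ\cap X^u$ is empty unless $u\le v$. In that case it is reduced and irreducible of dimension $\ell(v)-\ell(u)$, and the intersection is generically transverse \cite[Section~1.3]{Brion05}. Hence $\Lambda_w$ meets $X^u\times\frb$ properly, in a single component $\Gamma$ of multiplicity one. This component is the closure of the vector bundle
\[\{(x,\xi)\mid x\in X_w^\circ\cap X^u,\ \xi\in\frb_x\},\]
and it has dimension $\dim\frb-\ell(u)$.

Every $\frb_x$ contains a $B$-conjugate of $\frt$. So the points of this bundle with $\xi\in\frb^{\reg}$ are dense in $\Gamma$, and at these points $x=\phi_w(\xi)$. Thus $p$ maps $\Gamma$ birationally onto $\caV_{u,w}$. In particular $\caV_{u,w}$ is irreducible of codimension $\ell(u)$, and \eqref{eqn:push} becomes $c(w;u)=[\caV_{u,w}]$. The last assertion follows from the standard fact above.\qed

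\subsection{Proof of Theorem~\ref{thm:km}}
The group $B$ acts on $X_w$ through a finite-dimensional quotient $H=T\ltimes U$. Here $U$ is unipotent, it is transitive on each cell, and the weights of its Lie algebra are positive roots \cite[Section~7.1]{Kumar}. By Theorem~\ref{thm:main}, $\ch(X_w^\circ)=[\Lambda]$, where $\Lambda\subseteq X_w\times\frh$ is the stabilizer variety of $X_w^\circ$.

We degenerate $\Lambda$ to a union of products, as is done for the diagonal of $G/B$ in \cite{Brion05}. Choose a cocharacter $\lambda$ of $T$ that is negative on all simple roots. For $g\in U$, the element $g_t=\lambda(t)^{-1}g\lambda(t)$ tends to $1$ as $t\to0$. Put
\[\caL=\overline{\{(\lambda(t)x,\xi,t)\mid (x,\xi)\in\Lambda,\ t\ne0\}}\subseteq X_w\times\frh\times\C.\]
This family is flat over $\C$. It is stable under $T\times\C^*$, acting trivially on the base. So its special fiber satisfies $[\caL_0]=[\Lambda]$.

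Since $\Lambda$ is $U$-stable, the map $(x,\xi,t)\mapsto(gx,\Ad(g_t)\xi,t)$ preserves $\caL$. At $t=0$ this map is $(x,\xi)\mapsto(gx,\xi)$. Hence each component of $\caL_0$ is stable under $U$ acting on the first factor alone. Its projection to $X_w$ has a dense cell $X_u^\circ$, and all its fibers over that cell are equal. So the component is $X_u\times V$ for a $(T\times\C^*)$-stable subvariety $V\subseteq\frh$.

Therefore $c(w;u)$ is the class of an effective invariant cycle in $\frh$. By degree, this cycle has codimension $\ell(u)$. The fact recalled in Section~\ref{sec:proof-schubert} gives the stated form.

It remains to see that $c(w;u)\ne0$. Take $Q=X_w^\circ$ and a generic $\xi\in\frt$. The section $\sigma(\cdot,\xi)$ of $T_Z(-\log D)$ is $T$-invariant, and its zeros lie over $T$-fixed points. By Lemma~\ref{lem:key}, its only zero is the point $w\in X_w^\circ$. This zero is simple, because the weights of $T_wX_w^\circ$ are nonzero. So $c_0(X_w^\circ)$ is the class of the point $w$. Thus $c(w;u)|_{\hbar=0}$ is the coefficient of $[X_u]$ in that class. This is the restriction to $w$ of the dual Schubert class of $u$, which is nonzero for $u\le w$ \cite[Chapter~11]{Kumar}.\qed

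\subsection{Proofs of Corollaries~\ref{cor:upsilon} and~\ref{cor:logconcave}}
The stabilizer of a matrix $A$ has Lie algebra $\{\xi\mid\xi A+A\xi^t=0\}$. So the variety in Corollary~\ref{cor:upsilon} is $\Lambda_{Q_\pi}$, and the listed linear forms are the weights of its ambient space. That corollary now follows from Theorem~\ref{thm:main}, Lemma~\ref{lem:isolated}(c) and the fact in Section~\ref{sec:proof-schubert}.

For Corollary~\ref{cor:logconcave}, Theorem~\ref{thm:main} applies by Lemma~\ref{lem:isolated}(a),(b). Forget the action of $H$. Let $\overline\Lambda\subseteq X\times\PP(\frh\oplus\C)$ be the projectivization of the cone $\Lambda_Q\times\C$. It is irreducible of dimension $m=\dim\frh$. Passing to the quotient by $\C^*$ turns $\hbar$ into the hyperplane class $\eta$, so $[\overline\Lambda]=\sum_ic_i(Q)\,\eta^i$. Hence
\[a_i=\int_{\overline\Lambda}c_1(L)^i\,\eta^{m-i}.\]
Both classes are nef, and the Khovanskii-Teissier inequalities \cite[Section~1.6]{Lazarsfeld} finish the proof.\qed

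\section{Proofs of the $K$-theory results of Section~2}

\subsection{Proof of Proposition~\ref{prop:wy}}
For a symmetric matrix $A$, let $M$ be the block in rows $1,2$ and columns $3,4$. Let $N$ be the block in rows and columns $3,4$. Let $Y$ be the set of $A$ such that
\[A_{11}=A_{12}=A_{22}=0,\quad\text{and}\quad Mv=0,\ v^tNv=0\ \text{ for some }0\ne v\in\C^2.\]
This set is the birational image of a vector bundle over $\PP^1$. It is closed and irreducible of codimension $5$. It is stable under the lower triangular group and contains the permutation matrix of $\pi$. The codimension of $Q_\pi$ is half the sum of the length of $\pi$ and its number of $2$-cycles \cite{MP}, which is $(7+3)/2=5$. So $Y=\overline{Q_\pi}$.

On $Y$ the block $M$ has the form $(a_ie_j)$, with $i\in\{1,2\}$ and $j\in\{3,4\}$. The remaining condition is the vanishing of the irreducible polynomial
\[g=A_{33}e_4^2-2A_{34}e_3e_4+A_{44}e_3^2.\]
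So the entries of $M$ and $N$ generate, in the coordinate ring of $Y$, the subring of $\C[a,e,N]/(g)$ spanned by elements having the same degree in $a$ and in $e$. Give $a_i$ and $e_j$ the multidegrees $x_i$ and $x_j$. Then $g$ has multidegree $x_3^2x_4^2$, and the Hilbert series of this subring is
\[\frac{\sum_{k\ge0}h_k(x_1,x_2)\bigl(h_k(x_3,x_4)-x_3^2x_4^2\,h_{k-2}(x_3,x_4)\bigr)}{(1-x_3^2)(1-x_3x_4)(1-x_4^2)}.\]
Here $h_k$ is the complete homogeneous symmetric polynomial. Summing with $h_k(x_1,x_2)=(x_1^{k+1}-x_2^{k+1})/(x_1-x_2)$ gives
\begin{multline*}
\Upsilon^K_\pi=(1-x_1^2)(1-x_1x_2)(1-x_2^2)\Bigl(1-x_1x_2x_3x_4-x_3^2x_4^2\,h_2(x_1,x_2)\\
+x_1x_2x_3^2x_4^2(x_1+x_2)(x_3+x_4)-x_1^2x_2^2x_3^3x_4^3\Bigr).
\end{multline*}
The only term of top degree is $+x_1^5x_2^5x_3^3x_4^3$. Its degree is even, so its coefficient is still $+1$ after the substitution $x_i\mapsto1-x_i$.

Finally, the conditions defining $Y$ involve only the upper left $4\times4$ block. Consider the map sending four vectors in $\C^n$ to their Gram matrix. For $n\ge9$ its zero fiber is a reduced irreducible complete intersection \cite{KS}. So the map is flat, with reduced irreducible fibers. The preimage of $Y$ in the space of $n\times n$ matrices is therefore reduced and irreducible. It is the matrix orbit closure of \cite{WY}, and by flatness it has the same $K$-polynomial as $Y$.\qed

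\subsection{Proof of Proposition~\ref{prop:amss}}
Let $s$ be the reflection in a simple root $\alpha$, and let $p:G/B\to G/P_\alpha$ be the projection. If $ws>w$, then $[\caO_{X_{ws}}]=p^*p_*[\caO_{X_w}]$, and by \cite{AMSS24},
\[MC_y(X_{ws}^\circ)=(1+y\,T_p^*)\,p^*p_*MC_y(X_w^\circ)-MC_y(X_w^\circ).\]
Both families start with the class of the point $X_{\id}$.

Restrict $MC_y(X_w^\circ)$ and $[\caO_{X_w}]$ to a fixed point $v$, and divide by $\lambda_{-1}(T_v^*(G/B))$. Call the results $m_w(v)$ and $o_w(v)$. Then $m_{\id}(v)=o_{\id}(v)=\delta_{\id,v}$. Put $z=e^{v\alpha}$, the weight of $T_p^*$ at $v$. By the localization formula,
\[m_{ws}(v)=\frac{1+yz}{1-z}\bigl(m_w(v)+m_w(vs)\bigr)-m_w(v),\qquad o_{ws}(v)=\frac{o_w(v)+o_w(vs)}{1-z}.\]

Let all $e^{-\alpha_i}$ tend to $0$. Then $z\to0$ if $vs<v$, and $z\to\infty$ if $vs>v$. By induction on $\ell(w)$ all limits exist, and $o_w(v)\to\delta_{w,v}$. With $q=-y$, the limits $\overline m_w(v)$ satisfy
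\[\overline m_{ws}(v)=\begin{cases}\overline m_w(vs)&\text{if }vs<v,\\ (q-1)\,\overline m_w(v)+q\,\overline m_w(vs)&\text{if }vs>v.\end{cases}\]
This is the recursion defining the $R$-polynomials, so $\overline m_w(v)=R_{v,w}(q)$. We have $m_w(v)=\sum_uk(w;u)\,o_u(v)$, and the matrix $(o_u(v))$ tends to the identity. Hence $k(w;u)\to R_{u,w}(-y)$.

Thus \eqref{eqn:amss} would force the coefficients of every $R$-polynomial to alternate in sign. B.~Boe \cite{Boe} found that they need not. In type $D_4$ (see also \cite{KM}),
\[R_{\id,w_0}=q^{12}-4q^{11}+7q^{10}-8q^9+6q^8-4q^6+6q^4-8q^3+7q^2-4q+1.\]
Here $\ell(w_0)=12$ is even, while the coefficient of $y^6$ in $R_{\id,w_0}(-y)$ is $-4$.\qed

\section{Final remarks}
The section $\sigma$ appears in work of M.~Brion and R.~Joshua \cite{BJ}, and it underlies Huh's theorem \cite{Huh}. Huh uses resolutions with finitely many Borel orbits, on which the zeros of $\sigma$ have the expected dimension. Such resolutions are not available for general Schubert varieties. Our proof allows any resolution. It imposes finiteness only on $X$, and Lemma~\ref{lem:key} removes the boundary terms.

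For smooth $X$, being isolated means that a torus in the stabilizer has no zero normal weight. L.~Feh\'er and R.~Rim\'anyi \cite{FR} use this hypothesis to characterize CSM classes by interpolation. It cannot be dropped from Theorem~\ref{thm:main}. For the additive group acting on $\PP^1$, the open orbit has $[\Lambda_Q]=\hbar[\PP^1]$ but $\ch(Q)=\hbar[\PP^1]+[{\rm pt}]$.

For $G/B$, the varieties $\Lambda_w$ are fibers of the graphs that define the Weyl group action on Grothendieck's simultaneous resolution \cite{CG,BR}. Stable envelopes are obtained from such families by specialization \cite{MO}. For matrix Schubert cells, A.~Knutson and P.~Zinn-Justin \cite{KZJ} express CSM classes through the related lower-upper varieties. These are the closest antecedents of Theorem~\ref{thm:main} that we know.

Graham positivity in Theorem~\ref{thm:schubert} comes from the solvability of $B$, and it fails for individual orbits of a reductive group. For example, the open $SO_3$-orbit on $GL_3/B$ has finite stabilizers. By Theorem~\ref{thm:main} its class is $\hbar(\hbar^2-\beta^2)[GL_3/B]$, where $\beta$ is a root of $SO_3$. Our results do not settle the conjecture of W.~Graham, M.~Jeon and S.~Larson \cite{GJL} on equivariant Chern-Mather classes of $GL_p\times GL_q$-orbit closures. Nor does Proposition~\ref{prop:amss} decide the non-equivariant form of \eqref{eqn:amss}.

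Finally, our formula for $c(w;u)$ is geometric, and we have no combinatorial rule for it.

\begin{Problem}
Find an explicit Gr\"obner degeneration of $\caV_{u,w}$, and with it a positive combinatorial formula for $c(w;u)$.
\end{Problem}

\begin{thebibliography}{99}
\bibitem{Aluffi99} P.~Aluffi, \emph{Differential forms with logarithmic poles and Chern-Schwartz-MacPherson classes of singular varieties}, C.~R. Acad. Sci. Paris S\'er. I Math. {\bf 329} (1999).
\bibitem{AM09} P.~Aluffi and L.~Mihalcea, \emph{Chern classes of Schubert cells and varieties}, J. Algebraic Geom. {\bf 18} (2009).
\bibitem{AM16} P.~Aluffi and L.~Mihalcea, \emph{Chern-Schwartz-MacPherson classes for Schubert cells in flag manifolds}, Compos. Math. {\bf 152} (2016).
\bibitem{AMSS23} P.~Aluffi, L.~Mihalcea, J.~Sch\"urmann and C.~Su, \emph{Shadows of characteristic cycles, Verma modules, and positivity of Chern-Schwartz-MacPherson classes of Schubert cells}, Duke Math. J. {\bf 172} (2023).
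\bibitem{AMSS24} P.~Aluffi, L.~Mihalcea, J.~Sch\"urmann and C.~Su, \emph{Motivic Chern classes of Schubert cells, Hecke algebras, and applications to Casselman's problem}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 57} (2024).
\bibitem{BR} R.~Bezrukavnikov and S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 45} (2012).
\bibitem{Boe} B.~Boe, \emph{A counterexample to the Gabber-Joseph conjecture}, Contemp. Math. {\bf 139} (1992).
\bibitem{BFL} P.~Bressler, M.~Finkelberg and V.~Lunts, \emph{Vanishing cycles on Grassmannians}, Duke Math. J. {\bf 61} (1990).
\bibitem{Brion02} M.~Brion, \emph{Positivity in the Grothendieck group of complex flag varieties}, J. Algebra {\bf 258} (2002).
\bibitem{Brion05} M.~Brion, \emph{Lectures on the geometry of flag varieties}, in: Topics in cohomological studies of algebraic varieties, Birkh\"auser, 2005.
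\bibitem{BJ} M.~Brion and R.~Joshua, \emph{Equivariant Chow ring and Chern classes of wonderful symmetric varieties of minimal rank}, Transform. Groups {\bf 13} (2008).
\bibitem{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem{EG} D.~Edidin and W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. {\bf 131} (1998).
\bibitem{FR} L.~Feh\'er and R.~Rim\'anyi, \emph{Chern-Schwartz-MacPherson classes of degeneracy loci}, Geom. Topol. {\bf 22} (2018).
\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.
\bibitem{Graham} W.~Graham, \emph{Positivity in equivariant Schubert calculus}, Duke Math. J. {\bf 109} (2001).
\bibitem{GJL} W.~Graham, M.~Jeon and S.~Larson, \emph{Irreducible characteristic cycles for orbit closures of a symmetric subgroup}, arXiv:2603.28392.
\bibitem{Huh} J.~Huh, \emph{Positivity of Chern classes of Schubert cells and varieties}, J. Algebraic Geom. {\bf 25} (2016).
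\bibitem{KZJ} A.~Knutson and P.~Zinn-Justin, \emph{Generic pipe dreams, lower-upper varieties, and Schwartz-MacPherson classes}, preprint, 2024.
\bibitem{KM} H.~Ko and V.~Mazorchuk, \emph{Graded extensions of Verma modules}, preprint, 2022.
\bibitem{KS} H.~Kraft and G.~Schwarz, \emph{Representations with a reduced null cone}, in: Symmetry: representation theory and its applications, Birkh\"auser, 2014.
\bibitem{Kumar} S.~Kumar, \emph{Kac-Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.
\bibitem{Lazarsfeld} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem{LR} P.~LeVan and C.~Raicu, \emph{Euler obstructions for the Lagrangian Grassmannian}, Algebr. Comb. {\bf 5} (2022).
\bibitem{MP} E.~Marberg and B.~Pawlowski, \emph{$K$-theory formulas for orthogonal and symplectic orbit closures}, Adv. Math. {\bf 372} (2020).
\bibitem{MO} D.~Maulik and A.~Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque {\bf 408} (2019).
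\bibitem{MS} E.~Miller and B.~Sturmfels, \emph{Combinatorial commutative algebra}, Springer, 2005.
\bibitem{Ohmoto} T.~Ohmoto, \emph{Equivariant Chern classes of singular algebraic varieties with group actions}, Math. Proc. Cambridge Philos. Soc. {\bf 140} (2006).
\bibitem{Springer} T.~A.~Springer, \emph{Some results on algebraic groups with involutions}, Adv. Stud. Pure Math. {\bf 6} (1985).
\bibitem{Szechtman} F.~Szechtman, \emph{Equivalence and congruence of matrices under the action of standard parabolic subgroups}, Electron. J. Linear Algebra {\bf 16} (2007).
\bibitem{WY} B.~Wyser and A.~Yong, \emph{Polynomials for symmetric orbit closures in the flag variety}, Transform. Groups {\bf 22} (2017).
\end{thebibliography}

\end{document}
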